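\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb R}\def\pa{\partial}\def\na{\nabla}\def\z{\zeta}\def\s{\sigma}
\def\bu{\mathbf u}\def\bw{\mathbf w}\def\bt{\mathbf t}\def\bn{\mathbf n}
\def\cO{\mathcal O}\def\cM{\mathcal M}\def\cN{\mathcal N}\def\cY{\mathcal Y}
\def\cD{\mathcal D}\def\cL{\mathcal L}\def\sL{\mathsf L}\def\sH{\mathsf H}
\def\la{\langle}\def\ra{\rangle}\def\ls{\lesssim}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Triple deck for supersonic flows]{Validity of the Triple-Deck Expansion and Self-Induced Separation for Steady Supersonic Navier-Stokes-Fourier Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

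\begin{abstract}
Consider a supersonic laminar boundary layer on a flat no-slip wall which is insulated or isothermal. Triple-deck theory predicts that, as the viscosity $\varepsilon$ tends to zero, the layer interacts with the outer stream over distances of order $\varepsilon^{3/8}$, and that it can drive itself to separation. We justify the theory up to separation. Every smooth attached solution of the nonlinear triple-deck system, of any amplitude and at any Mach number greater than one, is a limit of exact solutions of the unforced steady Navier-Stokes-Fourier equations in the interaction region. We also prove that arbitrarily weak disturbances start free interactions in which the wall shear degenerates at a finite distance. Together these results give viscous flows which lose an arbitrarily large fraction of their skin friction within a distance $O(\varepsilon^{3/8})$, with no incident wave at leading order.
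\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
In Prandtl's theory the outer flow dictates the pressure. This fails when a supersonic boundary layer meets a wave or approaches separation, because the displacement of the layer then changes the pressure which drives it. Lighthill \cite{Li} found the linear mechanism. Stewartson-Williams \cite{SW} and Neiland \cite{Ne} turned it into the nonlinear triple-deck theory, the standard description of laminar separation and of weak shock/boundary layer interaction.

Guo-Wang \cite{GW} justified the Prandtl expansion for the steady compressible Navier-Stokes-Fourier equations (CNSF) at small Mach number, and asked about the interaction of the layer with a shock. In this paper we treat the interactive regime, for smooth waves and for the free interaction which is expected upstream of a shock.

Let $\varepsilon$ be the viscosity. We measure lengths in units of the layer thickness $\sqrt\varepsilon$ and put
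\[
h=\varepsilon^{1/8},\qquad \nu=\sqrt\varepsilon=h^4 .
\]
The steady CNSF for an ideal gas with velocity $\bu=(u,v)$ then read
\begin{equation}\label{NS}
\begin{cases}
\dv(\rho\bu)=0,\qquad p=\rho T,\\
\rho\,\bu\cdot\na\bu+\na p=\nu(\Delta\bu+\lambda\na\dv\bu),\\
c_p\rho\,\bu\cdot\na T-\bu\cdot\na p=\nu(\kappa\Delta T+\Phi),
\end{cases}
\end{equation}
where $\Phi=\frac12|\na\bu+\na\bu^T|^2+(\lambda-1)(\dv\bu)^2$, $\lambda,\kappa>0$ and $c_p>1$. Let $\gamma=c_p/(c_p-1)$. On the wall $y=0$ we impose
\begin{equation}\label{BC}
\bu=0,\qquad\text{and either}\quad T=1\quad\text{or}\quad T_y=0 .
\end{equation}

\noindent{\it The oncoming layer:} Let $U(y),\Theta(y)$ be smooth on $[0,\infty)$ and positive for $y>0$. Assume that they converge, with all derivatives and faster than any power, to constants $U_\infty,\Theta_\infty>0$. We assume $U(0)=0$, $U'(0)>0$, $\Theta(0)>0$, and $\Theta'(0)=0$ if the wall is insulated. By a choice of units, $U'(0)=\Theta(0)=1$ and the oncoming pressure is $1$. The Mach number $M=U/\sqrt{\gamma\Theta}$ is to satisfy
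\begin{equation}\label{sonic}
M_\infty>1,\qquad M=1\text{ at exactly one point }z_*,\qquad M'(z_*)>0 .
\end{equation}
The supersonic Blasius layer at Prandtl number one is an example. Put
\[
\beta=\sqrt{M_\infty^2-1},\qquad\alpha=\beta/(\gamma M_\infty^2).
\]

\noindent{\it The triple deck:} Let $X=hx$, $\eta=y/h$ and $Z=hy$. In the lower deck $u\approx h\hat u(X,\eta)$ and $p\approx1+h^2P(X)$, where
\[
\hat u\hat u_X+\hat v\hat u_\eta+P'=\hat u_{\eta\eta},\quad \hat u_X+\hat v_\eta=0,\quad (\hat u,\hat v)|_{\eta=0}=0,\quad \lim_{\eta\to\infty}(\eta-\hat u)=D(X).
\]
We use the von Mises variables $\z^2/2=\int_0^\eta\hat u$ and $\hat u=\z a(X,\z)$, so that $\eta=\int_0^\z a^{-1}$. With $b=a^2$ and $\sL=\z\pa_\z^2+3\pa_\z$, the system becomes
\begin{equation}\label{LD}
\z^2b_X+2P'=a\,\sL b,\qquad D=\int_0^\infty(a^{-1}-1)\,d\z .
\end{equation}
The wall shear is $\tau(X)=\hat u_\eta(X,0)=b(X,0)$.

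The upper deck carries an outgoing wave $A^+$ and an incident wave $A^-$. Its streamline displacement and pressure are
\[
A=A^+(X-\beta Z)+A^-(X+\beta Z),\qquad \mathcal P=\alpha^{-1}\pa_X\big[A^+(X-\beta Z)-A^-(X+\beta Z)\big].
\]
The decks are coupled by
\begin{equation}\label{match}
D=A(\cdot,0),\qquad P=\mathcal P(\cdot,0).
\end{equation}
Thus $D'=\alpha P+2(A^-)'$. A {\it free interaction} is the case $A^-=0$.

We write $f\in S^n$ if $f(X,\z)$ is smooth up to $\z=0$ and $|\pa_X^i\pa_\z^lf|\le C_{il}\la\z\ra^{n-l}$, locally uniformly in $X$, where $\la\z\ra=1+\z$. An {\it attached solution} on an open interval $I$ is a solution of \eqref{LD}-\eqref{match} on $I$ with $a>0$, $a-1\in S^{-2}$ and $A^\pm\in C_c^\infty(\R)$.

\subsection{Highlights of framework and main theorems}

\noindent$\bullet$ {\it Streamline coordinates.} We take the height of the streamlines as an unknown. This removes the continuity equation, and \eqref{NS} becomes a smooth map between fixed Banach spaces. An iteration in $h$-dependent symbol classes gives approximate solutions of any order. It then suffices to invert the linearization with a polynomial loss in $h$. This scheme, with a large exponential weight, goes back to Grenier \cite{Gr}.

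\smallskip
\noindent$\bullet$ {\it A weight beyond Lighthill's mode.} The lower deck changes by $O(1)$ over a distance $1/h$, so we use the weight $e^{-Nhx}$ with $N$ large. We test the momentum equations with the velocity perturbation along displaced streamlines, divided by $u$. This is related to the quotient estimates of Guo-Iyer \cite{GI} and Gao-Zhang \cite{GZ}, and to the displacement formulation of Frieman-Rotenberg \cite{FR}. The matching multiplier for the temperature is singular at the wall. We remove the singularity with the total enthalpy.

\smallskip
\noindent$\bullet$ {\it The subsonic sublayer.} The resulting energy is indefinite where $M<1$. A second multiplier corrects its sign and leaves one term, the wall pressure times the displacement. This term produces Lighthill's growing mode. We show that it has relative size $N^{-1/2}$. A multiplier of Morawetz type \cite{Mo} handles the sonic line.

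\smallskip
\noindent$\bullet$ {\it No singularity before separation.} In a free interaction the pressure is unknown and the problem is critical for the available bounds. A maximum principle shows that the velocity profile is convex. Convexity then prevents vorticity from concentrating at the wall while the wall shear stays away from zero.

\begin{theorem}[Main Theorem]\label{main}
Assume \eqref{sonic}. Let $(a,P,A^\pm)$ be an attached solution on $I$, and let $[X_0,X_1]\subset I$. For all small $h$, the problem \eqref{NS}-\eqref{BC} has a solution in
\[
\Omega_h=\{X_0<hx<X_1,\ y>0\}
\]
with $(\bu,T)\in H^3_{loc}(\overline{\Omega_h})$ and $\rho\in H^2_{loc}(\overline{\Omega_h})$, which tends to the free stream as $y\to\infty$. Uniformly in $\overline{\Omega_h}$,
\begin{equation}\label{rates}
\begin{gathered}
\big|u-U(y)-h\,(\hat u(X,\eta)-\eta)\,U'(y)\big|\ls h^{3/2},\qquad |T-\Theta(y)|\ls h,\\
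\big|v-h^2U(y)A_X(X,Z)\big|+\big|p-1-h^2\mathcal P(X,Z)\big|\ls h^{5/2},\\
|u_y(x,0)-\tau(X)|\ls h^{1/2}.
\end{gathered}
\end{equation}
\end{theorem}

\begin{theorem}[Self-induced separation]\label{sep}
Let $r\in C_c^\infty((0,1))$, $r\ge0$, $r\not\equiv0$. There are a finite $X_*>0$ and a solution of \eqref{LD} on $(-\infty,X_*)$, with $a>0$ and $a-1\in S^{-2}$, such that
\begin{equation}\label{kick}
D'=\alpha P+r,\qquad (a,P)=(1,0)\ \text{ for }X\le0 ,
\end{equation}
and
\[
P'\ge0,\qquad \hat u_{\eta\eta}\ge0,\qquad \liminf_{X\uparrow X_*}\tau(X)=0 .
\]
As $\|r'\|_{L^1}\to0$, we have $X_*>2$, and $a-1,P,D\to0$ uniformly on $X\le2$.
\end{theorem}

\begin{corollary}\label{cor}
For every $\delta>0$ there is $X_1>1$ such that, for all small $h$, \eqref{NS}-\eqref{BC} has a solution in $\{1<hx<X_1,\ y>0\}$ with the following properties.
\begin{enumerate}
\item On $hx=1$, $|u-U|\le\delta h$, $|v|+|p-1|\le\delta h^2$ and $|u_y(x,0)-1|\le\delta$.
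\item There is no incident wave at leading order: $|v-\alpha U(y)(p-1)|\le C_\delta h^{5/2}$ everywhere.
\item On $hx=X_1$, $0<u_y(x,0)<\delta$.
\end{enumerate}
\end{corollary}

\begin{remark}
The strip in Corollary \ref{cor} has physical length $O(\varepsilon^{3/8})$, and the outer flow converges to a uniform stream. Over such a distance Prandtl's theory predicts no change of the skin friction at leading order.
\end{remark}

\begin{remark}
Theorem \ref{main} is an existence theorem. The values on the lateral sides of $\Omega_h$ come from the construction, and uniqueness is not claimed. Reversed flow and discontinuous incident waves are not treated.
\end{remark}

\subsection{Literature review}

\noindent$\bullet$ {\it Steady Prandtl expansions}: For incompressible flows these were justified by Guo-Nguyen \cite{GN}, G\'erard-Varet-Maekawa \cite{GM}, Guo-Iyer \cite{GI}, Gao-Zhang \cite{GZ} and Iyer-Masmoudi \cite{IMa}, and in the axisymmetric case by Guo-Li-Ma-Zhang \cite{GLMZ}. For CNSF see Guo-Wang \cite{GW,GW2}. In all these works the leading pressure is given by the Euler flow.

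\noindent$\bullet$ {\it Separation under a given pressure}: We refer to Oleinik-Samokhin \cite{OS} for the classical theory and the maximum principle in von Mises variables. Sharp separation laws were obtained by Dalibard-Masmoudi \cite{DM} and Duong-Ghoul-Iyer-Maekawa \cite{DGIM}.

\noindent$\bullet$ {\it Triple-deck equations}: The formal theory is due to \cite{Li,SW,Ne} and Messiter \cite{Me}. For the unsteady model see \cite{IV,DG,GIM}. For the steady model with the incompressible pressure law, Iyer-Maekawa \cite{IM} proved local rigidity of the Couette flow, and Dong-Wang-Wu-Zhang \cite{DWWZ} constructed flows over a local roughness. These papers study the model itself. We know of no earlier rigorous derivation of a steady nonlinear triple deck from the Navier-Stokes equations, and of no earlier proof of self-induced separation.

\smallskip
\noindent{\it Organization of the paper:} Section \ref{s2} introduces the coordinates and the symbol classes. Section \ref{s3} treats the lower deck and proves Theorem \ref{sep}. Approximate solutions are built in Section \ref{s4}, and the linearized CNSF are solved in Section \ref{s5}. Section \ref{s6} proves Theorem \ref{main} and Corollary \ref{cor}.

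\section{Preliminary: Streamline Coordinates and Symbol Classes}\label{s2}

Fix a smooth nonincreasing $\chi$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. Define the following functions of $z\ge0$:
\[
j=U/\Theta,\qquad m=U^2/\Theta=\gamma M^2,\qquad k=1/m-1/\gamma .
\]
Then $k$ has the sign of $z_*-z$, and $k_\infty=-\alpha\beta$.

We write $y=Y(x,z)$, with $Y(x,0)=0$ and $J=Y_z>0$. From now on, subscripts $x,z$ denote derivatives in the variables $(x,z)$. The operators $\na,\dv,\Delta$ keep their Eulerian meaning:
\[
\na_1=\pa_x-Y_xJ^{-1}\pa_z,\qquad\na_2=J^{-1}\pa_z .
\]
Let $\bt=(1,Y_x)$ and $\bn=(-Y_x,1)$, so that $\bt\cdot\na=\pa_x$. We impose
\begin{equation}\label{vm}
\bu=u\bt,\qquad puJ=jT,\qquad\rho=p/T .
\end{equation}
Then $\dv(\rho\bu)=0$, and \eqref{NS} is equivalent to $F=0$, where
\begin{equation}\label{F}
\begin{aligned}
(F_1,F_2)&=j\bu_x+J\na p-\nu J(\Delta\bu+\lambda\na\dv\bu),\\
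F_3&=jT(c_p\log T-\log p)_x-\nu J(\kappa\Delta T+\Phi).
\end{aligned}
\end{equation}
The parallel flow $(Y,T,p)=(z,\Theta,1)$ has residual $F^0=-\nu(U'',0,\kappa\Theta''+U'^2)$.

Let $d=h+z/(1+z)$. For an $h$-dependent function we write $f=\cO(\omega)$ if
\[
|\pa_X^i\pa_z^lf|\le C_{iln}\,\omega\,d^{-l}\la hz\ra^{-n}\qquad\text{for all }i,l,n,
\]
uniformly in $h$. Put $\omega_s=h^{3+s}+h^{5/2+s}\la z\ra^{-2}$. A {\it correction of order $s$} is a triple $(\delta Y,\delta T,\delta p)$ which satisfies the homogeneous wall conditions and, with $\delta J=\delta Y_z$,
\begin{equation}\label{order}
\begin{gathered}
\delta Y=\cO(h^{1+s}),\qquad\delta J=\cO(h^{2+s}d^{-2}),\qquad\delta T=\cO(h^{2+s}d^{-1}),\\
\delta p=\cO(h^{2+s}),\qquad\delta p_z=\cO(\omega_s).
\end{gathered}
\end{equation}
A {\it residual of order $s$} satisfies $F_1,F_3=\cO(h^{3+s})$ and $F_2=\cO(\omega_s)$.

A {\it background} is a triple $(Y,T,p)$ such that $(Y-z,T-\Theta,p-1)$ is a correction of order $0$, $p_z=\cO(h^3)$ and $J\gtrsim1$. Its velocity is defined by \eqref{vm}. Then $u\approx U$, and
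\begin{equation}\label{bg}
\begin{gathered}
u/U-1=\cO(h^2d^{-2}),\qquad (\log\rho)_x=\cO(h^3d^{-1}),\qquad \na p=\cO(h^3),\\
Y_x,\ u_x,\ \na_1u,\ \na v=\cO(h^2),\qquad|\na^l(\bu,T)|\ls d^{1-l}\quad(l\ge1).
\end{gathered}
\end{equation}
The four quantities of size $\cO(h^2)$ vanish at $z=0$, so they are also $O(hU)$.

\section{Existence and Estimates for the Lower Deck}\label{s3}

\subsection{The linear problems}
\begin{proposition}\label{lin}
Let $a>0$, $a-1\in S^{-2}$ and $c_0\in S^0$ on $[0,X_1]$. Let $F\in S^0$ and $r\in C^\infty$ vanish for $X\le0$. Then
\begin{equation}\label{LL}
\z^2f_X+\pi'-a\sL f+c_0f=F,\qquad\Big(\int a^{-3}f\,d\z\Big)'=-\alpha\pi+r
\end{equation}
has a solution $f\in S^{-2}$, $\pi=\pi(X)\in C^\infty$. Moreover
\begin{equation}\label{LT}
c_p\z t_X-\kappa(at_\z)_\z=F,\qquad t=0\ \text{ or }\ t_\z=0\ \text{ at }\z=0,
\end{equation}
has a solution $t\in S^{-1}$. These solutions vanish for $X\le0$, and stay bounded in these spaces when the data do.
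\end{proposition}

We first pose \eqref{LL} on $\delta<\z<1/\delta$, with $f_\z=0$ at both ends. Divide the equation by $\z^2a^3$ and integrate by parts. The constraint then expresses $\pi'$ as a smooth function of $X$, $\pi$ and $f\in C^1[\delta,1/\delta]$. The truncated problem is therefore a uniformly parabolic Neumann problem with a nonlocal term of lower order, and it has a smooth solution. The same applies, locally in $X$, to the truncation of \eqref{LD}, \eqref{kick}.

In this section $\|\cdot\|$ is the norm of $L^2(d\z)$, and
\[
|f|_0=\|\z f\|,\qquad|f|_1^2=\|\sqrt\z f_\z\|^2+|f|_0^2 .
\]
In the variable $\z^{3/2}$ these are equivalent to the $L^2$ and $H^1$ norms of a radial function on $\R^2$. Hence, uniformly in $\delta$ and for $2\le p<\infty$,
\begin{equation}\label{GN}
\int\z^2|f|^p\ls|f|_0^2|f|_1^{p-2},\qquad\|f\|\ls|f|_0^{1/3}|f|_1^{2/3},\qquad\|f\|_{L^1\cap L^p}\ls|f|_1 ,
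\end{equation}
and $\z^{3/2}f^2\ls|f|_0|f|_1$ for $\z\ge1$. On the half-line the last bound holds for all $\z$, and $|f|_1$ may be replaced by $\|\sqrt\z f_\z\|$ in the scale invariant inequalities.

\begin{lemma}\label{basic}
Suppose that $a$, $a^{-1}$, $\la\z\ra^{-1/2}a_\z$, $c_0$ and $|a_X|_0$ are bounded on $[0,X_1]$. Let $Q=\int a^{-3}f$. Solutions of \eqref{LL} satisfy, uniformly in $\delta$,
\begin{gather}
\frac d{dX}\Big(\frac12\int\frac{\z^2f^2}{a^3}+\pi Q\Big)+c|f|_1^2\le C|f|_0^2+\pi r+\int\frac{Ff}{a^3},\label{en}\\
\cY(X):=\sup_{[0,X]}(|f|_0^2+\pi^2)+\int_0^X|f|_1^2\ls\int_0^X\|\la\z\ra^{-1}F\|^2+\Big(\int_0^X|r|\Big)^2.\label{star}
\end{gather}
\end{lemma}

\noindent{\bf Proof.} Test with $a^{-3}f$. We have $\pi'Q=(\pi Q)'+\alpha\pi^2-\pi r$, and
\begin{equation}\label{ibp}
-\int\frac{f\sL f}b=\int\frac{\z f_\z^2}b+\int(b^{-1})_\z(\z ff_\z+f^2)-\Big[\frac{f^2}b\Big]_\delta^{1/\delta}.
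\end{equation}
The term at $\z=\delta$ has a good sign. By \eqref{GN}, the other error terms, including $\int\z^2|a_X|f^2$, are at most $\epsilon|f|_1^2+C_\epsilon|f|_0^2$. This proves \eqref{en}.

Next, integrate the equation against a bump supported in $1<\z<2$, and then in $X$. This gives
\[
|\pi|\ls|f|_0+\int_0^X\big(|f|_1+\|\la\z\ra^{-1}F\|\big).
\]
Also $|Q|\ls\int_0^X(|\pi|+|r|)$. So \eqref{star} follows from \eqref{en} by Young's and Gronwall's inequalities. $\hfill\Box$

\medskip
\noindent{\bf Proof of Proposition \ref{lin}.} The pair $(f_n,\pi^{(n)})$, with $f_n=\pa_X^nf$, solves \eqref{LL} with new data $F_n,r_n$. In the commutators we express $\sL f_i$, $i<n$, by the equation. Then
\[
\|\la\z\ra^{-1}F_n\|+|r_n|\ls1+\sum_{i\le n}\big(|f_i|_0+\|f_i\|+|\pi^{(i)}|\big).
\]
By \eqref{star}, \eqref{GN} and induction, all $X$-derivatives are bounded uniformly in $\delta$. We let $\delta\to0$. The constraint passes to the limit because $\int_R^\infty|f|\ls R^{-1/2}|f|_0$. The limit satisfies
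\begin{equation}\label{ode}
f_\z=\z^{-3}\int_0^\z\xi^2\,\sL f(\xi)\,d\xi=\int_0^1s^2\,\sL f(s\z)\,ds .
\end{equation}
Bootstrapping with \eqref{ode} and the equation shows that $f$ is smooth up to $\z=0$, and that its derivatives grow at most polynomially.

On $\z\ge1$, the function $\pa_X^i\pa_\z^lf$ solves a parabolic equation with diffusion coefficient $a/\z$ and bounded lower order coefficients. By induction on $i$, and then on $l$, its source is $O(\z^{-2-l})$. Comparison with $Ke^{KX}\z^{-2-l}$ gives $f\in S^{-2}$.

For \eqref{LT}, subtract $(1-\chi(\z))(c_p\z)^{-1}\int_0^XF$ from $t$, so that the source lies in $S^{-3}$. Solve on $(0,1/\delta)$ with $\z+\delta$ in place of $\z$. Testing the $n$-th derivative of the equation with $\pa_X^nt$ bounds $\sqrt\z\,\pa_X^nt$ and $\pa_X^nt_\z$ in $L^2$, uniformly in $\delta$. We conclude as before, with the barrier $Ke^{KX}\z^{-1-l}$. $\hfill\Box$

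\subsection{The nonlinear problem}
Write $b_n=\pa_X^nb$ and $\Lambda(X)=\|b\|_{L^\infty}+\|b^{-1}\|_{L^\infty}+|b_1|_0$.

\begin{lemma}\label{local}
Problem \eqref{LD}, \eqref{kick} has a solution with $a>0$ and $a-1\in S^{-2}$ on some $(-\infty,X_*)$, $0<X_*\le\infty$. If $X_*<\infty$, then $\Lambda$ is unbounded. The last assertion of Theorem \ref{sep} holds.
\end{lemma}

\noindent{\bf Proof.} We work with the truncated problem. All bounds are uniform in $\delta$.

{\it Step 1. First derivative.} Test $(\z^2b_1+2P')/a=\sL b$ with a bump, and use \eqref{ode} with lower limit $\delta$. With constants depending only on the range of $b$,
\begin{equation}\label{Pb}
|P'|\ls1+|b_1|_0,\qquad|b_\z|\ls|P'|+\z^{1/2}|b_1|_0 .
\end{equation}
So Lemma \ref{basic} applies while $\Lambda$ is bounded. The pair $(b_1,2P')$ solves \eqref{LL} with $c_0=0$ and data
\[
F_1=(\z^2b_1+2P')\,b_1/(2b),\qquad r_1=-2r' ,
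\]
and here $Q=-2(\alpha P+r)$. By \eqref{en} and \eqref{GN},
\begin{equation}\label{calH}
\mathcal E:=\frac12\int\frac{\z^2b_1^2}{a^3}-4P'(\alpha P+r)\quad\text{satisfies}\quad\mathcal E'+c|b_1|_1^2\le C(\Lambda).
\end{equation}
Interpolating $|b(X)-b(X')|_0\le|X-X'|\sup\Lambda$ with \eqref{Pb} shows that $b$ is H\"older continuous in $X$ with values in $L^\infty$. Hence, if $\Lambda+|P|\le K$ at some point, then $\Lambda\le C(K)$ on a further interval of length $c(K)$.

For small $r$, \eqref{star} gives $\cY_1\ls\cY_1^2+\|r'\|_{L^1}^2$ on $X\le3$ while $\Lambda\le4$. Here $\cY_n$ denotes $\cY$ for the pair $(b_n,2P^{(n)})$. A continuity argument shows that $\cY_1$ is small there, and so are $b-1$, $P$ and $D$.

{\it Step 2. Higher derivatives.} Suppose $\Lambda$ is bounded on $[0,X_1]$. Then $\cY_1$ is bounded by \eqref{calH}. Let $n\ge2$, and assume that $\cY_i$ is bounded for $i<n$. Since $b_i=\int_0^Xb_{i+1}$, the norm $|b_i|_1$ is bounded for $i\le n-2$, and $|b_{n-1}|_1^2\ls\cY_n$.

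Differentiate $(\z^2b_1+2P')/a=\sL b$ and the constraint. Then $(b_n,2P^{(n)})$ solves \eqref{LL} with $c_0=0$. Up to bounded factors, $F_n$ is a sum of products $\z^2\prod b_i$ and $P^{(i_0)}\prod b_i$, and $r_n+2r^{(n)}$ is a sum of integrals $\int\prod b_i$. Each product has at least two factors, and its indices are positive with sum $n+1$.

The products containing the index $n$ are $\z^2b_1b_n$, $P'b_n$, $P^{(n)}b_1$ and $\int b_1b_n$. By \eqref{GN} their contribution to \eqref{star} is at most
\[
\epsilon\,\cY_n+C_\epsilon\int_0^X(1+|b_1|_1^2)\,\cY_n .
\]
Every other product contains at most two factors $b_{n-1}$, except for $\z^2b_1^3$ and $\int b_1^3$ when $n=2$. By \eqref{GN} it contributes $O(1+|b_{n-1}|_1^4)$ to $\|\la\z\ra^{-1}F_n\|^2$, or $O(1+|b_{n-1}|_1^3)$ to $|r_n|$. Since $|b_{n-1}|_1^2$ is integrable, we obtain
\[
\cY_n\ls1+\int_0^X\big(1+|b_1|_1^2+|b_{n-1}|_1^2\big)\cY_n ,
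\]
and $\cY_n$ is bounded. In particular the truncated solution exists as long as $\Lambda$ is bounded.

{\it Step 3. The limit.} For a sequence $\delta\to0$, let $X_*$ be the supremum of those $X_1$ for which $\sup_{[0,X_1]}\Lambda$ stays bounded along the sequence. By diagonal extraction, we may assume that no subsequence increases $X_*$ and that the solutions converge on $X<X_*$. The limit solves \eqref{LD}, \eqref{kick}. The bootstrap and the comparison argument of Proposition \ref{lin} give $b-1\in S^{-2}$. The lower order coefficients in that argument are bounded by \eqref{Pb} and Step 2.

Fix $X_1<X_*$. Comparison with $Ke^{KX}(\z^{-2}+\delta^4\z^2)$ shows that $|b_1|\ls\z^{-2}$ for $\z\ge1$ and $X\le X_1$, uniformly in $\delta$. So $\Lambda(X_1)$ converges. If $X_*<\infty$ and the limit had bounded $\Lambda$, then Step 1, started at an $X_1$ close to $X_*$, would contradict the definition of $X_*$. $\hfill\Box$

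\subsection{Proof of Theorem \ref{sep}}
Let $\psi=\z^2/2$. We use the total head, the vorticity and the curvature of the profile:
\[
\sH=P+\psi b,\qquad\omega=\sH_\psi=b+\tfrac12\z b_\z=\hat u_\eta,\qquad g=a\omega_\z=\hat u_{\eta\eta}.
\]
Equation \eqref{LD} says that $g=\sH_X=P'+\frac12\z^2b_1$. It follows that
\begin{equation}\label{g}
g_X=\hat ug_{\psi\psi}+\frac{a_X}ag,\qquad g|_{\psi=0}=P',\qquad D'=\int_0^\infty\frac{P'-g}{\z^2a^3}\,d\z .
\end{equation}

{\it Step 1. Signs.} Fix $X_1<X_*$ and a large $K$. Suppose that $e^{-KX}P'$ has a negative minimum $-\mu$ on $[0,X_1]$, attained at $X_2$. The maximum principle gives $g\ge-\mu e^{KX}/(1+\psi)$. By \eqref{g}, $D'(X_2)\le-c\mu e^{KX_2}$, with $c>0$ independent of $K$. But
\[
D'(X_2)\ge\alpha P(X_2)\ge-\alpha\mu e^{KX_2}/K,
\]
which is a contradiction for large $K$. So $P'\ge0$, and then $g\ge0$.

Thus $\omega$ increases in $\z$ from $\tau$ to $1$. Since $b$ is the average of $\omega$ over $(0,\psi)$,
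\begin{equation}\label{mono}
\tau\le b\le\omega\le1,\qquad0\le\z b_\z\le2,\qquad\int_0^\infty g\,d\z\le1 .
\end{equation}
The function $\sH-\psi=\int_0^Xg$ is at least $(P-\psi)_+$, and its integral in $\z$ is at most $X$. Hence
\begin{equation}\label{Pup}
P\ls X^{2/3},\qquad1-b\le2P/\z^2 .
\end{equation}

{\it Step 2. Blow-up would concentrate vorticity.} In this step and the next, suppose that $X_*<\infty$ and $\inf\tau>0$. By Lemma \ref{local}, $E=|b_1|_0$ is unbounded. Put
\[
\cD=\|\sqrt\z\,\pa_\z b_1\|,\qquad\ell=E^{-2/3},\qquad\operatorname{osc}(X,s)=\omega|_{\z=s}-\tau .
\]
Averaging $P'=g-\frac12\z^2b_1$ over $0<\z<s$ gives
\begin{equation}\label{Posc}
P'\ls\operatorname{osc}(X,s)/s+s^{1/2}E .
\end{equation}
With \eqref{Pb} and \eqref{mono}, this yields $P'+b_\z\ls1/\ell$. We now repeat the proof of \eqref{calH} on the half-line. By \eqref{ibp} and \eqref{mono},
\[
\mathcal E'+c\cD^2\ls1+\int\z^2|b_1|^3+\ell^{-1}\|b_1\|^2\ls1+E^2\cD+E^{4/3}\cD^{4/3}.
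\]
Add a constant to $\mathcal E$ so that $\mathcal E\approx1+E^2$. Then
\begin{equation}\label{ric}
\mathcal E'+c\cD^2\le C\mathcal E^2 .
\end{equation}
So $(1/\mathcal E)'\ge-C$. As $\mathcal E$ is unbounded, $1/\mathcal E\ls X_*-X$. Thus $\ell^3\ls X_*-X$ near $X_*$.

Choose $C_1$ so large that $(1/\mathcal E)'\ge1$ near $X_*$ whenever $\cD>C_1E^2$. The integral of $(1/\mathcal E)'$ over $W_s=(X_*-s^3,X_*)$ is negative. Therefore $\cD\le C_1E^2$ on a fixed positive fraction of $W_s$, for every small $s$.

At such a point $X$, rescale $\z$ by $\ell$ so that $E=1$ and $\cD\le C_1$. By \eqref{GN}, $\|b_1\|_{L^1\cap L^2}\ls1$ and $|b_1|\ls\z^{-3/4}$. Split $\int\z^2b_1^2$ at $1/K$ and $K$. On $\z>1/K$ use $\z^2b_1=2(g-P')$, and apply \eqref{Posc} with $s=1/K$. We get
\[
1\ls K^{-2}+\int_{1/K}^\infty g|b_1|+P'\ls K^{-1/2}+K\operatorname{osc}(X,K).
\]
Fix $K$ large and undo the scaling. Then $\operatorname{osc}(X,K\ell)\gtrsim1$. Since $\ell\ls s$ on $W_s$, there is $K'$ such that, for all small $s$,
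\begin{equation}\label{conc}
\int_0^{K's}\Gamma\,d\z\gtrsim s^3,\qquad\text{where}\quad\Gamma=\int_{W_s}g\,dX\ge0 .
\end{equation}

{\it Step 3. Vorticity does not concentrate.} The head $\sH$ increases in $X$ to a convex Lipschitz function $\sH_*(\psi)$, and $\Gamma=\sH_*-\sH(X_*-s^3,\cdot)$. The function $\sH_*$ has a right derivative at $0$. So on $0\le\psi\le R^2$, $\Gamma$ differs from a concave function by $o(R^2)$ as $R\to0$, uniformly in $s$.

By \eqref{mono}, the mean of $\Gamma$ on that interval is $O(s^3/R)$. A nonnegative concave function is at most twice its mean, so
\[
\sup_{\psi\le R^2}\Gamma\ls s^3/R+o(R^2).
\]
Take $R=ns$, let $s\to0$ and then $n\to\infty$. We find that $\sup_{\z\le K's}\Gamma=o(s^2)$, which contradicts \eqref{conc}. Hence $X_*<\infty$ implies $\liminf\tau=0$.

{\it Step 4. $X_*$ is finite.} Suppose $X_*=\infty$. If $P\equiv0$, then $g\equiv0$ and $D'\equiv0$, contrary to $r\not\equiv0$. So $P\gtrsim1$ and $D\gtrsim X$ for large $X$. By \eqref{mono} and \eqref{Pup}, $D\ls\sqrt{P/\tau}$. Hence $\tau\to0$.

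Integrate the momentum equation $\z^2a_X+P'/a=\omega_\z$ over $(0,X)\times(0,\z_1)$, where $\z_1^2=8P(X)$. By \eqref{Pup}, $\int_0^{\z_1}a^{-1}d\z\ge D$ on $(0,X)$. Thus $\int_0^XP'D\le X+\z_1^3/3\ls X$. It follows that $P(2X)-P(X)\ls1$, so that $P\ls\log X$.

On the other hand, $\omega_X=g_\psi$ gives
\[
\frac12\frac d{dX}\int_0^\infty(1-\omega)^2d\psi+\int_0^\infty\omega\Big(\frac{\pa\omega}{\pa\hat u}\Big)^2d\hat u=(1-\tau)P' .
\]
For large $X$, $\omega$ rises from $\tau\le1/4$ to $3/4$ within $\hat u\le\sqrt{8P}$, by \eqref{mono} and \eqref{Pup}. So the second integral is at least $cP^{-1/2}$. Hence $P^{3/2}\gtrsim X$, which contradicts $P\ls\log X$. The proof of Theorem \ref{sep} is complete. $\hfill\Box$

\section{Approximation Scheme}\label{s4}

\begin{proposition}\label{app}
Let an attached solution on $I$ be given, and let $I'\subset I$ be a compact interval. For every $n$ there is a background on $X\in\R$ whose residual is of order $n$ on $I'$ and which satisfies \eqref{rates} there.
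\end{proposition}

\noindent{\bf Proof.} {\it Step 1. Reduced equations.} We add a correction of order $s$ to a background, and write $\equiv$ for equality modulo residuals of order $s+\frac12$. In the classes $\cO$, the operators $\pa_x$ and $\na_1$ cost a factor $h$, while $\na_2$ costs $1/d$. By \eqref{order} and \eqref{bg}, the only terms of \eqref{F} whose variation matters are
\begin{equation}\label{red}
\begin{gathered}
ju_x+Jp_x-\nu(u_z/J)_z,\qquad mY_{xx}+p_z,\\
j(c_pT_x-\Theta p_x)-\nu\kappa(T_z/J)_z .
\end{gathered}
\end{equation}
The variations of the two viscous terms are $\cO(h^{3+s}(h/d)^3)$. On $z\ge\sqrt h$ they are negligible, and $u/U$ and $J$ equal $1+\cO(h)$. With $\varsigma=\delta T/\Theta-\delta p/c_p$, we obtain there
\begin{equation}\label{outer}
\delta F_1\equiv m(k\,\delta p+\varsigma-\delta J)_x,\qquad\delta F_3\equiv c_pU\varsigma_x .
\end{equation}

On $z\le4\sqrt h$ we may replace $U,\Theta$ by $z,1$, and $\delta p$ by its wall value. With $\z=z/h$, our backgrounds will satisfy there
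\begin{equation}\label{close}
J=a^{-1}+\cO(h^{5/2}d^{-2}),\qquad p=1+h^2P+\cO(h^{5/2}).
\end{equation}
For $J=1/a$ and $p=1+h^2P$, the first expression in \eqref{red} reduces to $h^3(\z^2b_X+2P'-a\sL b)/(2a)$. Let $s\ge\frac12$, $\delta J=-h^sf/(2a^3)$ and $\delta p|_{z=0}=h^{2+s}\pi/2$. Then on $z\le4\sqrt h$,
\begin{equation}\label{inner}
\delta F_1\equiv\frac{h^{3+s}}{2a}\big(\z^2f_X+\pi'-a\sL f+c_0f\big),\qquad c_0=-\frac{\sL b}{2a}.
\end{equation}
If instead $s\ge0$, $\delta Y=\delta p=0$ and $\delta T=h^{1+s}t(X,\z)$, then on the same set
\begin{equation}\label{innerT}
\delta F_1\equiv\delta F_2\equiv0,\qquad\delta F_3\equiv h^{3+s}\big(c_p\z t_X-\kappa(at_\z)_\z\big).
\end{equation}

{\it Step 2. Correction of the momentum equations.} Suppose \eqref{close} holds and the residual $F$ is of order $s\ge\frac12$. Cut $F$ off near the left end of the $X$-interval. This shortens the interval slightly, and will be done finitely many times. Let $\pa_x^{-1}$ denote integration from that end, and put
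\[
\varsigma=-\pa_x^{-1}F_3/(c_pU),\qquad g=\varsigma+\pa_x^{-1}F_1/m .
\]
In the upper deck we solve
\begin{equation}\label{wave}
q_z=k_\infty\delta p+(1-\chi(z))g,\qquad m_\infty q_{xx}+\delta p_z=-F_2 .
\end{equation}
This says that $(\pa_z\pm\beta\pa_x)(q_x\pm\alpha\,\delta p)=(1-\chi)g_x\mp\alpha F_2$, and the right side is $\cO(\omega_s)$. The characteristics have length $O(1/h)$. Integration along them gives a solution $(q^0,p^0)$ with zero upstream data, $q^0|_{z=0}=0$, and
\[
q^0=\cO(h^{1+s}),\qquad p^0=\cO(h^{2+s}),\qquad p^0_z=\cO(\omega_s).
\]

The function $h^{-3-s}\chi(z)F_1$ is bounded in $S^0$ as a function of $(X,\z)$. Let $(f,\pi)$ solve \eqref{LL} with source $-2ah^{-3-s}\chi(z)F_1$ and $r=2\alpha h^{-2-s}p^0|_{z=0}$. Put $Q=-\frac12\int a^{-3}f$ and
\[
q=q^0+h^{1+s}Q(X-\beta hz),\qquad\delta p=p^0+\alpha^{-1}h^{2+s}Q'(X-\beta hz).
\]
This pair solves \eqref{wave}. The constraint in \eqref{LL} says exactly that $\delta p|_{z=0}=h^{2+s}\pi/2$.

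With $\chi_h=\chi(z/\sqrt h)$, define
\begin{gather*}
\delta T=(1-\chi_h)\Theta\,(\varsigma+\delta p/c_p),\qquad\delta J^0=-\chi_h\frac{h^sf}{2a^3}+(1-\chi_h)(k\,\delta p+g),\\
e(z)=\int_0^z\delta J^0-q,\qquad\delta Y=\int_0^z\delta J^0-e(\infty)(1-\chi(hz)).
\end{gather*}
For $z\ge2$, $\delta J^0-q_z=(k-k_\infty)\delta p$, which decays rapidly in $z$. Since $f\in S^{-2}$ and $q|_{z=0}=h^{1+s}Q$, we find $e(\infty)=O(h^{3/2+s})$. Hence
\begin{equation}\label{Yq}
\delta J-\delta J^0=\cO(h^{5/2+s}),\qquad\delta Y-q=\cO(h^{2+s}d^{-1}+h^{3/2+s}),
\end{equation}
and we have a correction of order $s$.

By \eqref{wave} and \eqref{Yq},
\[
F_2+\delta F_2\equiv(m-m_\infty)q_{xx}+m(\delta Y-q)_{xx}\equiv0 .
\]
The inner part of the correction cancels $F_1$ by \eqref{inner}, and the outer part does so by \eqref{outer}. Where $0<\chi_h<1$ both formulas hold, and \eqref{outer} contains no $z$-derivative. So $F_1+\delta F_1\equiv0$ for all $z$. The new $F_3$ is of order $s$, and it is $\equiv0$ on $z\ge2\sqrt h$.

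{\it Step 3. Correction of the temperature.} Solve \eqref{LT} with source $-h^{-3-s}\chi(z)F_3$, using the new $F_3$, and add $\delta T=h^{1+s}\chi(z/(2\sqrt h))\,t$. By \eqref{innerT} and \eqref{outer}, the whole residual is now of order $s+\frac12$.

{\it Step 4. Start of the iteration.} The residual $F^0$ is of order $1$. Apply the formulas of Step 2 to the parallel flow, with $s=0$, $g=\varsigma=0$,
\[
q=hA(X,hz),\qquad\delta p=h^2\mathcal P(X,hz),
\]
and with $a^{-1}-1$ in place of $-h^sf/(2a^3)$. By \eqref{match}, the bounds \eqref{Yq} and \eqref{close} hold. Equation \eqref{LD} takes the place of \eqref{inner} in showing that $F_1\equiv0$. After Step 3 with $s=0$, the residual is of order $\frac12$.

We then repeat Steps 2-3 for $s=\frac12,1,\dots$. These corrections preserve \eqref{close} and $p_z=\cO(h^3)$. Finally we multiply $(Y-z,T-\Theta,p-1)$ by a cut-off in $X$ which equals $1$ near $I'$.

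{\it Step 5. The bounds \eqref{rates}.} Those for $v$, $p$, $T$ and the wall shear follow from \eqref{order}, \eqref{close} and \eqref{Yq}. For $u$, the construction gives
\[
u=U(z)a+O(h^{3/2})=U(za)+O(h^{3/2}),\qquad y=h\int_0^\z a^{-1}+O(h^{3/2}\la z\ra).
\]
So $h\hat u(X,y/h)=za+O(h^{3/2}\la z\ra)$. Also $za-y=O(h)$. Taylor expansion of $U(za)$ at $y$ gives the first bound in \eqref{rates}. $\hfill\Box$

\section{Existence and Uniform Estimate for the Linearized Equations}\label{s5}

Let $\s=Nh$. In this section all integrals and norms carry the weight $e^{-2\s x}$, and $\|\cdot\|$ is the $L^2$ norm on $\R\times\R_+$. We regard $F$ as a function of $(u,T,Y)$, through \eqref{vm}. Let $\cL$ be its derivative at a background. It acts on
\[
\mathbb X=\big\{V=(\delta u,\delta T,q)\in(H^3)^3:\ Uq_x\in H^3\big\},
\]
where $q=\delta Y$. The wall conditions $\delta u=q=0$, and $\delta T=0$ or $\delta T_z=0$, are part of the definition of $\mathbb X$.

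\begin{theorem}\label{inv}
There are $N$ and $C$, depending only on the bounds of the background, such that for small $h$ the operator $\cL:\mathbb X\to(H^1)^3$ is invertible and $\|\cL^{-1}\|\le h^{-C}$.
\end{theorem}

We always take $h$ small in terms of $N$. The symbol $o(1)$ denotes a quantity which is arbitrarily small if $N$ is large and then $h$ is small. At each $z$, the adjoint of $\pa_x$ is $\pa_x^*=2\s-\pa_x$, and
\[
\|\pa_x^*f\|_{L^2_x}=\|f_x\|_{L^2_x}\ge\s\|f\|_{L^2_x}.
\]
Both operators are invertible. Since $gf_x=(gf)_x-g_xf$,
\begin{equation}\label{dx}
\|\pa_x^{-1}(gf_x)\|_{L^2_x}\le\sup_x\big(|g|+\s^{-1}|g_x|\big)\,\|f\|_{L^2_x}.
\end{equation}

\subsection{The linearized system}
Put
\[
\bw=\delta\bu/u,\qquad\theta=\delta T/T,\qquad\varpi=\delta p,\qquad\pi=\varpi/p,\qquad\varrho=\pi-\theta .
\]
From \eqref{vm},
\begin{equation}\label{con}
w_2=q_x+Y_xw_1,\qquad q_z=-J(w_1+\varrho),\qquad J\dv\bw=-(J\varrho)_x .
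\end{equation}
Note that $w_2$ vanishes on the wall, while $w_1$ need not. We also use Alinhac's good unknowns \cite{Al},
\[
\dot\bu=u\bw-q\na_2\bu,\qquad\dot T=T\theta-q\na_2T .
\]
They satisfy the homogeneous wall conditions. The variation of an Eulerian derivative $\na^lf$ is $\na^l\dot f+q\na_2\na^lf$. Varying the identity $\dv\bu=-u(\log\rho)_x$ gives
\begin{equation}\label{div}
\dv\dot\bu=-u\varrho_x+w_1\dv\bu-q\na_2\dv\bu .
\end{equation}

Let $\Xi=(\bw,\theta,\pi,q/U)$. By \eqref{bg}, the system $\cL V=f$ takes the form
\begin{align}
(ju\bw)_x+J\na\varpi-\nu J(\Delta\dot\bu+\lambda\na\dv\dot\bu)&=(R_1,R_2),\label{L1}\\
jT(c_p\theta-\pi)_x-\nu\kappa J\Delta\dot T&=R_3,\label{L3}
\end{align}
where
\begin{equation}\label{R}
R=f+O(h^3)\,\Xi+O(\nu)\,U\na\bw .
\end{equation}
The coefficients in \eqref{R} have derivatives bounded by powers of $1/h$. Nothing else about $R$ will be used. Define
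\begin{gather*}
\cD^2=\nu\big(\|\sqrt U\na\bw\|^2+\|\na\theta\|^2+\|w_1\|^2_{z=0}\big),\\
\cN^2=\cD^2+\s\big(\|U\bw\|^2+\|\sqrt U\theta\|^2+\|\pi\|^2\big),\qquad\cM=\cN+h^{-2}\|f\| .
\end{gather*}

For $0<\ell\le1$ we have $\|g\|^2\ls\ell\|\sqrt Ug_z\|^2+\ell^{-2}\|Ug\|^2$. Take $\ell=N^{-1/3}h$ and $g=\bw,\theta$. For $q/U$ use Hardy's inequality on $z<1$, and $\s\|q\|\le\|q_x\|$ on $z>1$. This gives
\begin{equation}\label{Xi}
\|\Xi\|\ls N^{-1/6}h^{-3/2}\cM,\qquad\|R\|\ls N^{-1/6}h^{3/2}\cM,\qquad\|(\dot\bu,\dot T)\|_{H^1}\ls h^{-2}\cM .
\end{equation}

\subsection{Estimate of higher derivatives}
\begin{lemma}\label{reg}
For $V\in\mathbb X$ it holds that
\[
\|\na\varpi\|\ls h^{-2}\cM,\qquad\|V\|_{\mathbb X}\le h^{-C}\big(\cN+\|f\|_{H^1}\big).
\]
\end{lemma}

\noindent{\bf Proof.} {\it Step 1.} In the variables $(x,y)$, equations \eqref{div}-\eqref{L3} read
\begin{equation}\label{eul}
\begin{gathered}
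\na\varpi-\nu(\Delta\dot\bu+\lambda\na\dv\dot\bu)=\mathbf g,\qquad-\nu\kappa\Delta\dot T-\bu\cdot\na\varpi=g_3,\\
\dv\dot\bu+p^{-1}\bu\cdot\na\varpi-T^{-1}\bu\cdot\na\dot T=g_0,
\end{gathered}
\end{equation}
with $|\mathbf g|+|g_3|\ls|R|+|\Xi|+U|\na\bw|+|\na\theta|$ and
\[
g_0=\frac uT\big((q\na_2T)_x-\theta T_x\big)+\frac{u\pi p_x}p+w_1\dv\bu-q\na_2\dv\bu .
\]
Let $E=\|\na\varpi\|+\nu\|\na^2(\dot\bu,\dot T)\|$ and $E_1=\nu\|\na\na_1(\dot\bu,\dot T)\|$. We claim that
\begin{equation}\label{EK}
E\ls K:=\|(\mathbf g,g_3,\varpi)\|+\nu\|g_0\|_{H^1}+\|(\dot\bu,\dot T)\|_{H^1}.
\end{equation}
We follow Matsumura-Nishida \cite{MN}. The weight may be ignored, since multiplying the unknowns by $e^{-\s x}$ changes $K$ by $O(\s)(K+E)$. The coefficients are uniformly Lipschitz, $\bu=0$ on the wall, and $v=O(h^2)$. Transport terms are integrated by parts with Friedrichs' lemma.

Test the first two equations with $-\nu\na_1^2\dot\bu$ and $-\nu T^{-1}\na_1^2\dot T$. Use the third equation in the pressure term $-\nu\int\na_1\varpi\,\na_1\dv\dot\bu$. The two terms containing $uT^{-1}\na_1\varpi\,\na_1^2\dot T$ cancel, and we obtain $E_1^2\ls KE+h^2E^2$.

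Ne\v cas' inequality $\|g\|\ls\|g\|_{H^{-1}}+\|\na g\|_{H^{-1}}$, with $g=\na_1\varpi$, gives $\|\na_1\varpi\|\ls K+E_1$. The second momentum equation and the third equation of \eqref{eul} give
\begin{equation}\label{tr}
\na_2\varpi+\nu(1+\lambda)p^{-1}\bu\cdot\na\na_2\varpi=g_*,\qquad\|g_*\|\ls K+E_1+h^2E .
\end{equation}
Testing with $\na_2\varpi$ shows that $\|\na_2\varpi\|\ls\|g_*\|$. The equations themselves then bound $\nu\na_2^2(\dot\bu,\dot T)$. This proves \eqref{EK}. By \eqref{bg} and \eqref{Xi}, $K\ls h^{-2}\cM+\nu E$, and the first assertion follows.

{\it Step 2.} We recover $q$ from
\[
uq_x=\bn\cdot\dot\bu+uqJ_x/J,\qquad(uq)_z=-uJ\,(\dot u/u+\varrho).
\]
Division by $u$ maps $H^n\cap H^1_0$ to $H^{n-1}$, and Hardy's average $g\mapsto u^{-2}\int_0^zug$ is bounded on $H^{n-1}$ near the wall. So for $n=2,3$, bounds for $(\dot\bu,\dot T)$ in $H^n$ and for $(\varpi,q)$ in $H^{n-1}$ imply a bound for $(\delta u,\delta T,q,Uq_x)$ in $H^n$. The loss is a power of $1/h$.

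The case $n=2$ gives
\[
\|(\mathbf g,g_3)\|_{H^1}+\nu\|g_0\|_{H^2}\ls h^{-C}(\cN+\|f\|_{H^1})+\nu\|\na^2\varpi\| .
\]
Now apply \eqref{EK} to $\na_1(\dot\bu,\dot T,\varpi)$, and differentiate \eqref{tr} and the two second order equations in $y$. The commutators are of lower order, apart from the terms $\nu\|\na^2\varpi\|$ and $h^2\nu\|\na^3\dot T\|$, which are absorbed. This bounds $(\dot\bu,\dot T)$ in $H^3$ and $\varpi$ in $H^2$. The case $n=3$ finishes the proof. $\hfill\Box$

\subsection{Energy estimate}
Let $e=Jp$ and $\bar m=u^2/T$, so that $ju=e\bar m$ and $jT=eu$. For a small constant $z_0$, put
\[
\phi=(1-u)\chi(z/z_0),\qquad G(w,\theta)=\bar mw^2+c_p\theta^2-c_p\phi\,(\theta+\bar mw/c_p)^2 .
\]
On the support of $\phi$ we have $1-\phi\ge u$ and $\bar m\ls z_0u$. Hence $G\gtrsim U^2w^2+U\theta^2$.

\begin{lemma}\label{energy}
If $z_0$ is small, it holds that
\[
c\cD^2+\s\int e\big[G(w_1,\theta)+\bar mq_x^2+2\pi(w_1-\theta)+\pi^2\big]\le o(1)\cM^2 .
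\]
\end{lemma}

\noindent{\bf Proof.} Let $\sH=\theta+\bar m\,\bt\cdot\bw/c_p$, the normalized variation of the total enthalpy. We test \eqref{L1} and \eqref{L3} with
\[
\bw-\phi\sH\bt\qquad\text{and}\qquad\frac{\theta-\phi\sH}u=\frac{1-\phi}u\,\theta-\frac{\phi u}{c_pT}\,\bt\cdot\bw .
\]
The factor $(1-\phi)/u=\chi+(1-\chi)/u$ is bounded and Lipschitz, and it is bounded below independently of $z_0$. Both multipliers are $O(|\Xi|)$. By \eqref{Xi}, $R$ contributes $o(1)\cM^2$, and so does any term $O(h^3|\Xi|^2)$.

{\it Step 1. Inviscid terms.} In the terms multiplied by $\phi\sH$, the derivatives of the pressure cancel. The terms with $\bw_x$ and $\theta_x$ come from the symmetric bilinear form of
\[
e\big(\bar m|\bw|^2+c_p\theta^2-c_p\phi\sH^2\big)=e\big(G(w_1,\theta)+\bar mq_x^2\big)+O(h^2U^2)|(\bw,\theta)|^2 .
\]
After integration by parts they give $\s$ times the integral of this form. The $x$-derivatives of its coefficients, and the term with $(ju)_x$, contribute $O(h)\int(U^2|\bw|^2+U\theta^2)$. This is $O(N^{-1})\cN^2$.

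Up to $O(h^3|\Xi|^2)$, the pressure terms which remain are $J\bw\cdot\na\varpi-J\theta\varpi_x$. By \eqref{con} their integral is
\[
2\s\int J\varpi(w_1-\theta)+\int\varpi(J\pi)_x=\s\int e\big[2\pi(w_1-\theta)+\pi^2\big]+O(h)\|\pi\|^2 .
\]

{\it Step 2. Viscous terms.} By \eqref{Xi} and Lemma \ref{reg},
\begin{equation}\label{harm}
\nu\int|\Xi|\Big(\sqrt{U/h}\,|\na\bw|+|\na(\theta,\pi)|+h^{-1}|\Xi|\Big)+\nu\|(\theta,\pi)\|_{z=0}^2=o(1)\cM^2 .
\end{equation}
We integrate by parts in the variables $(x,y)$ and discard all terms of this kind. They include the terms in which a derivative falls on the weight. Write $u_y=\na_2u$. By \eqref{bg} and \eqref{con}, up to errors $O(\min(1,\sqrt{U/h})\,|\Xi|)$,
\[
\na\dot u=u\na w_1+u_y(-w_2,\,2w_1+\varrho),\qquad\na\dot v=u\na w_2+u_y(0,\,w_2).
\]
So the multiplier $\bw$ produces $\nu\int Ju\,(|\na\bw|^2+\lambda(\dv\bw)^2)$, together with
\[
\nu\int Ju_y\big[\na_2(w_1^2+\varrho w_1+w_2^2)-w_1\na_2\varrho-w_2\dv\bw\big].
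\]
By \eqref{con} and \eqref{harm}, the last integral reduces to $-\nu\int_{z=0}u_y(w_1^2+\varrho w_1)$.

On the wall the full multiplier equals $(w_1-\theta,0)$. So the first integration by parts gave the boundary term $\nu\int_{z=0}u_y(2w_1+\varrho)(w_1-\theta)$. The two wall terms add up to
\[
\nu\int_{z=0}u_y\big[w_1^2-(2w_1+\varrho)\theta\big]\ge c\nu\|w_1\|_{z=0}^2-o(1)\cM^2 .
\]

The heat equation has no wall term, under either boundary condition. Since $\na\dot T=T\na\theta+O(|\Xi|)$, it produces $\nu\kappa\int JTu^{-1}(1-\phi)|\na\theta|^2$. All the other terms containing $\phi\sH$ are bounded by \eqref{harm} and by
\[
C\nu\int\phi\,U|\na\bw|\big(|\na\theta|+U|\na\bw|\big)\le C\sqrt{z_0}\,\cD^2 ,
\]
with $C$ independent of $z_0$. We fix $z_0$ small and absorb them. $\hfill\Box$

\subsection{Estimates for the pressure}
Let $\Pi=\pa_x^{-1}\varpi$. Write $\bar g=\int\phi_hg\,dz$, where $\phi_h=h^{-1}\phi_1(z/h)$ and $\phi_1\ge0$ is a bump on $(1,2)$ with integral one; this bar is applied only to $\varpi$ and $\Pi$. We use the Bernoulli and entropy variables
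\[
B=\bar mw_1+\pi,\qquad\varsigma=\theta-\pi/c_p .
\]
The second corresponds to the pseudo entropy of \cite{GW}.

\begin{lemma}\label{press}
The following estimates hold.
\begin{enumerate}
\item[(a)] $\|\Pi_z+juq_x\|\ls\s^{-1}h^{3/2}\cM$.
\item[(b)] $\|\bar\varpi\|_{L^2_x}\ls N^{-1/2}\cM$, and $\s U(z)\|q(\cdot,z)\|_{L^2_x}\ls\cM$ for all $z$.
\item[(c)] Let $g_1,g_2\in W^{1,\infty}(\R_+)$ be fixed, with $g_2=0$ near $0$. Then
\[
\s\int e\pi(g_1B+g_2\varsigma)=o(1)\cM^2 .
\]
\item[(d)] For fixed small $\delta_*>0$,
\[
\s\|\pi\|^2_{|z-z_*|<\delta_*}\ls\s\|\pi\|^2_{|z-z_*|>\delta_*}+\s\|Uq_x\|^2+o(1)\cM^2 .
\]
\end{enumerate}
\end{lemma}

\noindent{\bf Proof.} (a) Put $\varpi^e=\varpi-\nu(1+\lambda)\dv\dot\bu$ and $\dot\omega=\na_1\dot v-\na_2\dot u$. The component of \eqref{L1} along $\bn$ is
\[
(1+Y_x^2)\varpi^e_z=Y_xJ\varpi^e_x+\nu J\dot\omega_x-\bn\cdot(ju\bw)_x+\bn\cdot(R_1,R_2).
\]
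Divide by $1+Y_x^2$ and apply $\pa_x^{-1}$. Since $\bn\cdot\bw=q_x$ and $\bn_x=O(h^3)$, \eqref{dx} and \eqref{Xi} give (a) with $\varpi^e$ in place of $\varpi$. By \eqref{div}, $\dv\dot\bu=-(u\varrho)_x+g$ with $\|g_z\|\ls h^{-1}\cM$. So $\nu\|\pa_x^{-1}\pa_z\dv\dot\bu\|\ls h^2\cM$, and (a) follows. In particular,
\begin{equation}\label{Pi}
\|\Pi_z\|\ls\s^{-1/2}\cM,\qquad\|\Pi\|_{H^1}\ls\s^{-3/2}\cM .
\end{equation}

(b) The first component of \eqref{L1} is
\[
\varpi_x=J^{-1}\big[-(juw_1)_x+Y_x\Pi_{zx}+R_1\big]+\nu(\na_1f_1+\na_2f_2),\qquad|f_i|\ls|\na\dot\bu| .
\]
Integrate against $\phi_h$, move the $z$-derivatives off $f_i$, and apply $\pa_x^{-1}$. By \eqref{dx},
\[
h^{1/2}\|\bar\varpi\|_{L^2_x}\ls h\|Uw_1\|+h^2\|\Pi_z\|+\s^{-1}\|R\|+\frac\nu{\s h}\|\na\dot\bu\|_{z<2h}.
\]
Since $\|\na\dot\bu\|_{z<2h}\ls h^{-3/2}\cM$, the right side is $O(N^{-1/2}h^{1/2})\cM$. For the second bound, note that $U(z)\ls U(z')$ when $z\le z'$. Hence
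\[
\s^2U(z)^2\|q(\cdot,z)\|^2_{L^2_x}\ls\s^2\|Uq\|\,\|Uq_z\|\le\s\|Uq_x\|\,\|Uq_z\|\ls\cN^2 .
\]

(c) The first component of \eqref{L1} can also be written as
\[
(eB)_x=(Y_x\varpi)_z+\nu J(\na_1f_1+\na_2f_2)+R_1 .
\]
On the wall $f_2=u_y(2w_1+\varrho)$. By \eqref{Xi} and \eqref{harm}, $(eB)_x$ is $O(h^{3/2})\cM$ in the dual of $H^1$. By \eqref{L3}, the same is true of $g_2\varsigma_x$. Test these against $g_1(\pa_x^*)^{-1}\varpi$ and $(\pa_x^*)^{-1}\varpi$, whose $H^1$ norms obey \eqref{Pi}. We get
\[
\s\Big|\int g_1\varpi eB\Big|+\s\Big|\int g_2\varpi\varsigma\Big|\ls h\cM^2 .
\]
This implies (c), because $p=1+O(h^2)$, and $J=1+O(h^2)$ on the support of $g_2$.

(d) Near $z_*$ the coefficients differ from those of the parallel flow by $O(h^2)$. For that flow $w_1+\varrho=B/m-\varsigma-k\pi$. So \eqref{L1}, \eqref{con} and the bounds in the proof of (c) show that
\[
mq_{xx}+\pi_z\qquad\text{and}\qquad q_{xz}-k\pi_x
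\]
are $O(h^{3/2})\cM$ in $H^{-1}$ near $z_*$. Let $g=\chi(|z-z_*|/\delta_*)$. Test the two expressions with $gk\pi$ and $-gmq_x$, which are $O(h^{-2})\cM$ in $H^1$. This gives
\[
\int\Big[2\s gkm\,\pi q_x-\tfrac12(gk)'\pi^2+\tfrac12(gm)'q_x^2\Big]=O(h^{-1/2})\cM^2 .
\]
Multiply by $\s$. Since $k'(z_*)<0$, we obtain (d). $\hfill\Box$

\subsection{Proof of Theorem \ref{inv}}
{\it Step 1. A second identity.} Let $\iota>0$ be small. Choose a smooth nonincreasing function $c(z)$ such that $c=2$ near $0$, $c=0$ near infinity, $c-1$ has the sign of $z_*-z$, and $|zc'|\le\iota$. A slowly varying function of $\log z$ will do. By Lemma \ref{press}(a) and \eqref{Xi},
\[
\s\int\varpi(cq)_z=\s\int\Pi_z\,c\,(q_x-2\s q)=-\s\int c\,ju\,q_x(q_x-2\s q)+o(1)\cM^2 .
\]
The part containing $2\s q$ is $O(\s^{1/2})\cM^2$ by (b). Therefore
\begin{equation}\label{second}
\s\int ce\big[\bar mq_x^2-\pi(w_1+\pi-\theta)\big]=-\s\int c'\varpi q+o(1)\cM^2 .
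\end{equation}

Write $\varpi=\bar\varpi+(\Pi-\bar\Pi)_x$ on the right. By (b), the mean $\bar\varpi$ contributes at most $C_\iota N^{-1/2}\cM^2$. By (a), on the support of $c'$,
\[
\|(\Pi-\bar\Pi)(\cdot,z)\|_{L^2_x}\le CU(z)\int_0^z\|Uq_x\|_{L^2_x}\,dz'+C_\iota\s^{-1}h^{3/2}\cM .
\]
Move $\pa_x$ onto $q$ and use Hardy's inequality. With $C$ independent of $\iota$,
\[
\s\Big|\int c'\varpi q\Big|\le C\iota\,\s\|Uq_x\|^2+o(1)\cM^2 .
\]
Add \eqref{second} to Lemma \ref{energy}, and fix $\iota$ small. For some $c_1>0$,
\begin{gather}
c_1\big(\cD^2+\s\|Uq_x\|^2\big)+\s\int e\mathcal Q\le o(1)\cM^2,\label{sum}\\
\mathcal Q=G(w_1,\theta)+(2-c)\pi(w_1-\theta)+(1-c)\pi^2 .\notag
\end{gather}

{\it Step 2. Positivity.} Choose $z_1$ so small that $c=2$ and $\bar m$ is small on $z\le2z_1$. There
\[
\mathcal Q+2\pi B=G(w_1,\theta)+\pi^2+2\bar m\pi w_1\gtrsim U^2w_1^2+U\theta^2+\pi^2 .
\]
On $z\ge z_1$ we may use the coefficients of the parallel flow, at the cost of $O(h^2)\cN^2$. Substituting $w_1=(B-\pi)/m$ and $\theta=\varsigma+\pi/c_p$, we find
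\[
\mathcal Q=G(B/m,\varsigma)+(c-1)k\,\pi^2+\pi(g_1B+g_2\varsigma),
\]
where $g_1,g_2$ are bounded Lipschitz functions of $z$. The coefficient $(c-1)k$ is nonnegative, and it is bounded below outside any neighborhood of $z_*$.

We patch the two formulas with $\chi(z/z_1)$. Lemma \ref{press}(c) removes the products $\pi B$ and $\pi\varsigma$, and (d) supplies $\pi$ near $z_*$. So \eqref{sum} yields $\cN^2\le o(1)\cM^2$. We now fix $N$. Then $\cN\ls h^{-2}\|f\|$, and Lemma \ref{reg} gives
\begin{equation}\label{apriori}
\|V\|_{\mathbb X}\le h^{-C}\|\cL V\|_{H^1}.
\end{equation}

{\it Step 3. Surjectivity.} Multiplying $(Y-z,T-\Theta,p-1)$ by $t\in[0,1]$ joins the background to the parallel flow. At the parallel flow, subtract $t(qF^0)_z$ from $\cL V$. This term is of the type allowed in \eqref{R}. So \eqref{apriori} holds along both paths. By the method of continuity, it suffices to treat the last operator. It is the Eulerian linearization of \eqref{NS} at $(U,0,\Theta)$, acting on $(\dot\bu,\dot T,\varpi)$, with $Uq_x=\dot v$.

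Replace $\pa_x$ by $s=\s+i\xi$. The continuity equation gives $\dot v_z$. The normal momentum equation gives $(1+\nu(1+\lambda)sU)\varpi_z$, and this factor does not vanish. We obtain a first order system of six ordinary differential equations for $(\dot u,\dot u_z,\dot v,\varpi,\dot T,\dot T_z)$. Its coefficients are smooth on $[0,\infty)$ and converge at infinity.

The limit system has no nonzero solution proportional to $e^{ilz}$, $l\in\R$. Indeed, multiply its equations by the conjugates of $\dot\bu,\theta,\pi$ and take real parts. This gives
\[
\s\Big(m_\infty|\bw|^2+2\operatorname{Re}(\pi\overline{w_1})+\gamma^{-1}|\pi|^2+c_p|\varsigma|^2\Big)\ls\nu\s^2|(\bw,\theta)|^2 ,
\]
and the form on the left is positive definite because $m_\infty>\gamma$. By the symmetry $z\mapsto-z$, exactly three solutions of the limit system decay. There are three wall conditions, so the problem on the half-line is Fredholm of index zero.

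It is also injective: for an element $V_0$ of the kernel, apply \eqref{apriori} to $\chi(|x|/n)e^{sx}V_0(z)$ and let $n\to\infty$. So it is invertible, continuously in $\xi$. Hence the range of our operator contains all smooth data with compact support in $\xi$. The range is closed by \eqref{apriori}, so the operator is onto. $\hfill\Box$

\section{Proof of Main Theorem}\label{s6}

\noindent{\bf Proof of Theorem \ref{main}.} Choose cut-offs $\chi_1(X),\chi_2(X)$ supported in a compact interval $I'\subset I$, with $\chi_1=1$ near $[X_0,X_1]$ and $\chi_2=1$ on the support of $\chi_1$. Let $W=(u,T,Y)$ be the background of Proposition \ref{app}. The terms of order $s\ge1$ do not affect its bounds as $h\to0$. So $N$ and $C$ in Theorem \ref{inv} do not depend on $n$. On $I'$ the weight $e^{-2\s x}=e^{-2NX}$ is bounded above and below.

For $V\in\mathbb X$ supported in $I'$, the functions $\delta u/U$, $q_x$ and $q_z$ belong to the algebra $H^2$. Hence, for small $V$, so do the perturbations of $p=jT/(uJ)$ and of the coefficients of $\na$. The perturbation of $v=uY_x$ belongs to $H^3$, because $\delta u\,\pa^3q_x=(\delta u/U)\,U\pa^3q_x\in L^2$. Therefore
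\[
\mathcal R(V)=F(W+V)-F(W)-\cL V
\]
is a smooth map into $H^1$ on a ball of radius $h^{C'}$, and
\[
\|\mathcal R(V)-\mathcal R(V')\|_{H^1}\le h^{-C'}\big(\|V\|_{\mathbb X}+\|V'\|_{\mathbb X}\big)\|V-V'\|_{\mathbb X},
\]
with $C'$ independent of $n$. Also $\|\chi_1F(W)\|_{H^1}\ls h^n$. For large $n$ and small $h$, the map
\[
V\longmapsto-\cL^{-1}\Big(\chi_1\big[F(W)+\mathcal R(\chi_2V)\big]\Big)
\]
is a contraction on the ball $\|V\|_{\mathbb X}\le h^{n/2}$. Its fixed point satisfies $F(W+V)=0$ wherever $\chi_1=1$.

The map $(x,z)\mapsto(x,Y+q)$ is a $C^1$ diffeomorphism of class $H^3_{loc}$, and it carries $W+V$ to a solution of \eqref{NS}-\eqref{BC} in $\Omega_h$. By Sobolev embedding, $V$ changes the quantities in \eqref{rates} by an arbitrarily high power of $h$, and its contribution vanishes as $y\to\infty$. So \eqref{rates} follows from Proposition \ref{app}. $\hfill\Box$

\medskip
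\noindent{\bf Proof of Corollary \ref{cor}.} Apply Theorem \ref{sep} with a small $r$, and choose $X_1\in(2,X_*)$ with $\tau(X_1)<\delta/2$. Let $A^-=-\frac12\int_X^\infty r$, cut off in $X<0$. Let $A^+=D-A^-$, cut off between $X_1$ and $X_*$. This is an attached solution near $[1,X_1]$.

For $X\ge1$ and $Z\ge0$ we have $A^-(X+\beta Z)=0$, so that $A_X=\alpha\mathcal P$. On $X=1$ the quantities $\tau-1$ and $\mathcal P$ are small with $r$, and so is $|\hat u-\eta|\le D$. The three assertions now follow from \eqref{rates}. $\hfill\Box$

\end{document}
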